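\documentclass[12pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{lmodern,microtype,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\boldsymbol 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\Large\bf The Weyl remainder of sub-Laplacians on\\ closed contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}. Let $N_M(\lambda)$ count the eigenvalues of the sub-Laplacian on a closed contact sub-Riemannian three-manifold $M$. For every smooth metric and density we prove
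\[
 N_M(\lambda)=A_M\lambda^2+O_M\bigl(\lambda(\log\log\lambda)^7\bigr).
\]
This is optimal apart from the exponent $7$, since Mao and Zhang showed that the remainder is $\Omega_\pm(\lambda\log\log\lambda)$ on Heisenberg manifolds. On those manifolds it also improves their upper bound $O(\lambda(\log\lambda)^{2/3})$. If the Reeb flow is Anosov, we prove that the remainder is $O_M(\lambda)$, the order that Strichartz had conjectured in the Heisenberg case.

\medskip
\noindent\textbf{MSC2020.} Primary 35P20, 58J50; Secondary 53C17, 11L07, 35S30

\smallskip
\noindent\textbf{Keywords.} Weyl law; Contact manifold; Sub-Laplacian; Reeb flow; Exponential sums

\section{Introduction}

On a Heisenberg manifold the spectrum is explicit, and the Weyl remainder is a classical arithmetic error term. A general contact manifold has no symmetry and no explicit spectrum. We show that in dimension three its remainder is nevertheless controlled by arithmetic, and we determine the largest possible size of the remainder up to a power of $\log\log\lambda$.

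Let $M$ be a closed three-manifold with a contact distribution $\mathcal H$, a smooth metric on $\mathcal H$, and a smooth positive density. Let $\cL=-\operatorname{div}\nabla_{\mathcal H}$, and let $N_M(\lambda)$ be the number of its eigenvalues in $[0,\lambda]$. Locally and up to sign, there is one contact form $\vartheta$ for which $d\vartheta|_{\mathcal H}$ is the area form. The Weyl law \cite{Met76,MS78,VHT18} reads
\begin{equation}\label{weyl}
 N_M(\lambda)\sim A_M\lambda^2,\qquad A_M=\frac1{32}\int_M|\vartheta\wedge d\vartheta|.
\end{equation}
Put $R_M(\lambda)=N_M(\lambda)-A_M\lambda^2$. For $M=\Gamma\backslash\mathbb H_1$ with its standard structure, Strichartz \cite{Str16} proved $R_M(\lambda)=O(\lambda\log\lambda)$ and conjectured $O(\lambda)$. Mao and Zhang \cite{MZ26} disproved the conjecture, showing that
\begin{equation}\label{mz}
 R_M(\lambda)=\Omega_\pm(\lambda\log\log\lambda),\qquad R_M(\lambda)=O\bigl(\lambda(\log\lambda)^{2/3}\bigr).
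\end{equation}
Both papers also treat $\Gamma\backslash\mathbb H_d$.

\subsection{Main results}

Our first theorem makes no assumption on the metric or on the dynamics.

\begin{theorem}\label{main}
For every closed contact sub-Riemannian three-manifold $M$,
\[
 N_M(\lambda)=A_M\lambda^2+O_M\bigl(\lambda(\log\log\lambda)^7\bigr)\qquad(\lambda\to\infty).
\]
\end{theorem}

The unbounded factor disappears under hyperbolicity. If $\mathcal H$ is not orientable, the Reeb flow of $\vartheta$ is taken on the orientation cover of $\mathcal H$.

\begin{theorem}\label{anosov}
If the Reeb flow is Anosov, then $N_M(\lambda)=A_M\lambda^2+O_M(\lambda)$.
\end{theorem}

\begin{remark}
(1) By \eqref{mz}, the exponent $7$ cannot be replaced by a number smaller than $1$. We do not determine the best exponent.

(2) Equivalently, the $j$th eigenvalue is $(j/A_M)^{1/2}+O((\log\log j)^7)$, and the error is bounded in the Anosov case. The Anosov condition is open. It holds when $\vartheta$ is the Liouville form on the unit cotangent bundle of a negatively curved surface.

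(3) Let $S_r$ be the sawtooth sums of \cite{MZ26}. Theorem~\ref{main} and \cite[Proposition~2.1]{MZ26} give $S_{1/2}(T)\ll(\log\log T)^7$. The identities in \cite[Lemma~4.3]{MZ26} transfer this to $S_0$ and to every $S_{d/2}$. Hence the remainder on $\Gamma\backslash\mathbb H_d$ is $O(\lambda^d(\log\log\lambda)^7)$ for all $d$. We make no claim about variable metrics in dimension greater than three.
\end{remark}

\subsection{Proof strategy}

Near its characteristic cone, $\cL$ is a product $\Omega\sR$ up to a bounded operator and a flat error. Here $\Omega$ is a harmonic oscillator with odd eigenvalues $m$, the Landau levels, and $\sR$ quantizes the Reeb flow. We therefore count the eigenvalues of $\sR$ below $\lambda/m$ on each level. H\"ormander's method has error $O(\lambda/m)$ on level $m$. This cannot be improved level by level, and it sums to $\lambda\log\lambda$. We need cancellation between the levels, and obtain it in three steps.

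First, we follow $e^{it\sR}$ for $|t|\le c\log\lambda$, uniformly in $m$. Each short time interval contributes an average of the exponentials
\[
 \frac\lambda m\exp\Bigl(i\frac\lambda m\,S\Bigl(\frac{m^2}\lambda\Bigr)\Bigr),\qquad\im S\ge0.
\]
The averaging measure has bounded mass and does not depend on $m$, however degenerate the closed Reeb orbits are.

Second, we sum over $m$. For small $m$ the phase is $x/m+\alpha m$ with arbitrary $\alpha$. Vinogradov's method, which gives the exponent $2/3$ in \eqref{mz}, requires $\log m\gg(\log x)^{2/3}$. Theorem~\ref{arith} gives cancellation as soon as $\log m$ is large compared with $(\log\log x)^5$.

Third, the flat error matters when $m$ is close to $\sqrt\lambda$. There we use the geodesic flow. Its fast rotation depends strongly on the distance from the characteristic cone, and this makes recurrence rare.

\subsection{Backgrounds}

The leading term \eqref{weyl} goes back to M\'etivier \cite{Met76} and to Menikoff and Sj\"ostrand \cite{MS78}. Melrose \cite{Mel84} analyzed the wave trace in the three-dimensional contact case; see also \cite{CdV23}. If $Q$ is the homogeneous dimension, the wave group at bounded times leads to remainders on the scale $\lambda^{(Q-1)/2}$, as in Savale's quasi-contact theorem \cite{Sav19}. Here that scale is $\lambda^{3/2}$. We know of no published bound of order $\lambda^{1+\varepsilon}$ for a general contact metric.

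The factorization $\Omega\sR$ is due to Melrose and to Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{VHT18}; see \cite{RV15} for the magnetic analogue. Proposition~\ref{nf} is a variant of it. Ivrii \cite{Ivr98} used the slow drift to sharpen remainders for strong magnetic fields. We use the coherent states of \cite{CR97,CRR99} and the recurrence argument of Duistermaat and Guillemin \cite{DG75}. Theorem~\ref{anosov} is an analogue of B\'erard's theorem \cite{Ber77}.

The upper bound in \eqref{mz} rests on the work of Walfisz \cite{Wal63}. Our arithmetic argument instead combines the collision count behind Gallagher's larger sieve \cite{Gal71} with a moment bound in the manner of Rudin \cite{Rud60}. Counting relations among reciprocals of primes is an idea of Karatsuba \cite{Kar95}.

Section~\ref{pre} contains the smoothing lemmas and the normal form, and Section~\ref{sum} the exponential sum estimate. The two main theorems are proved in Sections~\ref{pmain} and~\ref{panosov}.

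\section{Preliminaries}\label{pre}

Implied constants may depend on $M$. We write $e(x)=e^{2\pi ix}$ and $\hat\nu(t)=\int e^{it\xi}\,d\nu(\xi)$. \emph{Negligible} means $O(\lambda^{-N})$ for every $N$, in trace norm for operators. Operators act on half-densities, and $\Psi^k$ denotes the classical pseudodifferential operators of order $k$. Microlocal identities hold modulo smoothing operators. We use the semiclassical calculus of \cite{DS99,Zwo12}, including symbols that vary on a scale $h^\gamma$ with $\gamma<1/2$.

\subsection{Smoothing}

\begin{lemma}\label{smooth}
There are $k_0$ and $A_M'$ such that, for $g\in C_c^\infty((-2,2))$ and $\lambda\ge1$,
\[
 \Tr g(\cL/\lambda)=\int_0^\infty g(s)\,(2A_M\lambda^2s+A_M'\lambda)\,ds+O(\|g\|_{C^{k_0}}).
\]
\end{lemma}

\begin{proof}
In Darboux coordinates centered at $x\in M$, we have $\cL=-b^{-1}\sum X_i\,b\,g^{ij}X_j$ on functions, where $X_1,X_2$ are the standard fields of $\mathbb H_1$. Extend $b$ and $g^{ij}$ to be constant outside a compact set. Let $\cL_\epsilon$, $|\epsilon|\le1$, be obtained by composing them with the dilation $(y_1,y_2,y_3)\mapsto(\epsilon y_1,\epsilon y_2,\epsilon^2y_3)$. Finite propagation speed \cite{Mel86} and scaling give
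\[
 g(\epsilon^2\cL)(x,x)=\epsilon^{-4}\Theta_g(\epsilon)+O(\|g\|_{C^{k_0}}),\qquad\Theta_g(\epsilon)=g(\cL_\epsilon)(0,0).
\]

The operators $\cL_\epsilon$ satisfy uniform maximal subelliptic estimates \cite{RS76}. Commuting with weights shows that $(\cL_\epsilon-z)^{-1}$ gains two horizontal derivatives on polynomially weighted horizontal Sobolev spaces. For bounded $z$ its norm is polynomial in $|\im z|^{-1}$. Each $\partial_\epsilon^j\cL_\epsilon$ has horizontal order two and polynomially bounded coefficients. The Dirac mass lies in the spaces of order $-3$. Apply the Helffer--Sj\"ostrand formula to $(1+s)^2g(s)$, multiply by $(1+\cL_\epsilon)^{-2}$, and differentiate in $\epsilon$. This gives $\|\Theta_g\|_{C^4}\ll\|g\|_{C^{k_0}}$, uniformly in $x$.

Dilation by $-1$ conjugates $\cL_\epsilon$ to $\cL_{-\epsilon}$. Hence $\Theta_g(\epsilon)=a_0(g)+\epsilon^2a_2(g)+O(\epsilon^4\|g\|_{C^{k_0}})$. The distributions $a_0,a_2$ are supported in $[0,\infty)$. They are homogeneous of degrees $1$ and $0$, because $\Theta_{g(c^2\cdot)}(\epsilon)=c^{-4}\Theta_g(c\epsilon)$. Integrate in $x$, and identify the leading constant by \eqref{weyl}.
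\end{proof}

Put $\kappa=1/(k_0+10)$. Fix a smooth real $f$ such that $v=\one_{(-\infty,0]}-f$ is supported in $[-1,1]$ and has vanishing moments of orders $0,\dots,4/\kappa$. Set $v_\lambda(s)=v((s-\lambda)/\lambda^{1-\kappa})$. If $\cL'-\cL$ is bounded and self-adjoint, the counting function $N'$ of $\cL'$ satisfies
\begin{equation}\label{red}
 N'(\lambda)=A_M\lambda^2+\Tr v_\lambda(\cL')+O(\lambda).
\end{equation}
Indeed, Lemma~\ref{smooth} gives $\Tr f((\cL-\lambda)/\lambda^{1-\kappa})=A_M\lambda^2+O(\lambda)$. It also shows that $O(\lambda^{2-\kappa})$ eigenvalues lie within $2\lambda^{1-\kappa}$ of $\lambda$. Moving each eigenvalue by $O(1)$ therefore changes this trace by $O(\lambda)$.

The following Tauberian inequality keeps the oscillating term, so that it can later be summed over the levels.

\begin{lemma}\label{taub}
Fix $t_0>0$. Let $\lambda^{1/4}\le W\le\lambda$, $\varepsilon=\lambda^{-\kappa/2}/W$ and $t_0/2\le T\le\lambda$. Let $\nu$ be a positive measure of mass $O(\lambda^3)$. Suppose that $\hat\nu$ is negligible for $\varepsilon\le|t|\le t_0$, and that intervals of length $1/\varepsilon$ have measure at most $\mathcal D/\varepsilon$. Then
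\[
 \pm\int v\Bigl(\frac{\xi-\xi_0}W\Bigr)d\nu(\xi)\le\frac{C\mathcal D}T+\int k^\pm(t)e^{-it\xi_0}\hat\nu(t)\,dt+O(\lambda^{-\infty}).
\]
The smooth functions $k^\pm$ depend only on $t_0$ and $T$, and are supported in $t_0/2\le|t|\le T$. They and all their derivatives are $O(1/|t|)$.
\end{lemma}

\begin{proof}
Take $\xi_0=0$. Let $\psi\ge0$ be a Schwartz function of integral one with spectrum in $[-1,1]$. The function $r=\one_{(-\infty,0]}*\psi-\one_{(-\infty,0]}$ decreases rapidly, and so does $r^*(\xi)=\sup_{|\xi'-\xi|\le1}|r(\xi')|$. For large $C$, the function $B^\pm=(\pm\one_{(-\infty,0]}+Cr^*)*\psi$ exceeds $\pm\one_{(-\infty,0]}$ by a rapidly decreasing function $r^\pm\ge0$. Thus $\pm v(\xi/W)$ is at most the Schwartz function
\[
 u(\xi)=\pm v(\xi/W)+r^\pm(T\xi)=B^\pm(T\xi)\mp f(\xi/W).
\]

Let $\chi\in C_c^\infty((-1,1))$ be even and equal to one on $[-1/2,1/2]$. Split the Fourier integral for $\int u\,d\nu$ with the cutoffs $\chi(t/2\varepsilon)$, $\chi(t/t_0)-\chi(t/2\varepsilon)$ and $1-\chi(t/t_0)$. The first part is $\int u\,b\,d\xi$, where $b^{(j)}\ll\mathcal D\varepsilon^j$. By the moment conditions it is $\ll\mathcal DW(W\varepsilon)^{4/\kappa}+\mathcal D/T\ll\mathcal D/T$. The second part is negligible. In the third, $f(\xi/W)$ contributes negligibly. The transform of $B^\pm(T\xi)$ has the form $b^\pm(t/T)/t$ for $t\ne0$, with $b^\pm$ smooth and supported in $[-1,1]$. This gives $k^\pm$.
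\end{proof}

\subsection{The normal form}

The principal symbol $p$ of $\cL$ vanishes to second order on the symplectic cone $\Sigma=\mathcal H^\perp\setminus0$. The subprincipal symbol is zero. The model space is $\R^3_{\sigma,u,y}$, with dual variables $\tau>0,u^*,y^*$. Put
\[
 \Omega_0=D_u^2D_\sigma^{-1}+u^2D_\sigma,\qquad\zeta=(u,u^*/\tau),\qquad w=(y,y^*/\tau),\qquad\sigma'=\sigma+\frac{uu^*}{2\tau}.
\]
The symbol of $\Omega_0$ is $\tau|\zeta|^2$. Its flow rotates $\zeta$ with period $\pi$ and fixes $\sigma',w,\tau$. On the fibre $D_\sigma=\mu$, the operator $\Omega_0$ has eigenvalues $m=1,3,5,\dots$. Its normalized eigenfunctions are the Hermite functions $e_m^\mu(u)=\mu^{1/4}e_m^1(\sqrt\mu\,u)$.

\begin{proposition}\label{nf}
There are self-adjoint $\Omega,\sR\in\Psi^1(M)$, with $\sR\ge1$ and principal symbols $I\ge0$ and $\rho>0$, such that $I^{-1}(0)=\Sigma$ and the following hold.

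(i) Modulo $\Psi^0$, the operator $\cL$ equals $\cL'=\frac12(\Omega\sR+\sR\Omega)+F$, where $F\in\Psi^2$ is self-adjoint and its complete symbol vanishes to infinite order on $\Sigma$.

(ii) A cone $\{I<\eta_0\rho\}$ is covered by finitely many \emph{normal charts}. Each is mapped by a homogeneous canonical transformation onto a box $\{|\sigma'|<c,\ |\zeta|^2<\eta_0,\ |w|<c\}$. On each there is a microlocally unitary classical Fourier integral operator $U$, quantizing this map, such that microlocally
\[
 U\Omega=\Omega_0U,\qquad U\sR=D_\sigma U.
\]
\end{proposition}

\begin{proof}
\emph{The symbols.} The Hessian of $p$ makes the symplectic normal bundle of $\Sigma$ a complex line bundle. Apply the contact neighborhood theorem \cite[Section~2.5]{Gei08} to $\Sigma/\R_+\subset S^*M$. It extends the rotation of this bundle to a homogeneous Hamiltonian circle action near $\Sigma$. Let $I\ge0$ be its Hamiltonian, with period $\pi$. Then $p=\rho_0I+O(3)$, where $\rho_0>0$ is invariant and $O(k)$ denotes vanishing to order $k$ on $\Sigma$.

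Let $\bar p$ be the circle average of $p$. If $p-\bar p=O(k)$ with $k\ge3$, solve $\rho_0\{I,g\}=p-\bar p$ with $g=O(k)$ homogeneous of degree one. Then $p\circ\exp H_g$ is invariant modulo $O(k+1)$. By Borel's construction we can conjugate the action so that $p-\bar p$ is flat on $\Sigma$. By Whitney's theorem on even functions, $\rho=\bar p/I$ is smooth, positive and invariant. Extend $I$ and $\rho$ positively away from $\Sigma$.

On $\{\rho=1\}$ the Liouville form is a contact form with Reeb field $H_\rho$, and the circle preserves it. Apply the equivariant Darboux theorem on an invariant transversal to $H_\rho$ at a point of $\Sigma$. Two invariant primitives of the symplectic form there differ by the differential of an invariant function, which we absorb into the flow coordinate. This gives homogeneous canonical coordinates in which $I=\tau|\zeta|^2$ and $\rho=\tau$.

\emph{The global operators.} Quantize $I,\rho$ by self-adjoint $\Omega_1,\sR_1$ with zero subprincipal symbols. A local homogeneous canonical transformation has a microlocally unitary quantization that preserves the vanishing of subprincipal symbols \cite{Wei75}. Hence in each chart $U\Omega_1U^*-\Omega_0$ and $U\sR_1U^*-D_\sigma$ have order $-1$. It follows that $-e^{i\pi\Omega_1}\in1+\Psi^{-1}$ near $\Sigma$. Near $\Sigma$ define
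\[
 \Omega=\Omega_1-\frac1{i\pi}\log(-e^{i\pi\Omega_1}),\qquad\sR=\frac1\pi\int_0^\pi e^{i\theta\Omega}\sR_1e^{-i\theta\Omega}\,d\theta,
\]
where the logarithm is an asymptotic series. Then $e^{i\pi\Omega}=-1$ and $[\Omega,\sR]=0$ there. Both corrections have order $-1$. We cut them off away from $\Sigma$, and arrange $\sR\ge1$ by a smoothing change. Let $F$ be the Weyl quantization of $p-I\rho$, patched with a quadratic partition of unity. Then $\cL$ and $\cL'$ have the same principal and subprincipal symbols, which proves (i).

\emph{The charts.} Put $\Omega'=U\Omega U^*$. The operator $J=\pi^{-1}\int_0^\pi e^{i\theta\Omega_0}e^{-i\theta\Omega'}d\theta$ lies in $1+\Psi^{-1}$ and satisfies $\Omega_0J=J\Omega'$. Replacing $U$ by $J(J^*J)^{-1/2}U$ gives $U\Omega=\Omega_0U$. Now $U\sR U^*=D_\sigma+V$, where $V\in\Psi^{-1}$ commutes with $\Omega_0$. Solve $\partial_\sigma B=V$ and average $B$ over the circle. Conjugation by $e^{iB}$ fixes $\Omega_0$ and lowers the order of $V$. Iteration and asymptotic summation prove (ii).
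\end{proof}

Near $\Sigma$ we write $\Phi_{t,\theta}=\exp(tH_\rho+\theta H_I)$. We have $\rho(s\vartheta)=|s|$, so $\Phi_{t,0}$ restricts to the Reeb flow on $\Sigma\cap\{\rho=1\}$; see \cite[Section~2.4]{VHT18}. Fix $t_0>0$ so small that every Reeb segment of length $100t_0$ lies well inside a normal chart.

\begin{lemma}\label{trans}
Near a point of $\Sigma$ that lies in two normal charts, $U'U^*=\mathsf WA$ microlocally. Here $A\in\Psi^0$ has a principal symbol of modulus one that is independent of $\sigma$. The operator $\mathsf W$ acts on $e^{i\mu\sigma}e_m^\mu(u)\psi(y)$ by applying to $\psi$ the time-one propagator of
\[
 \mu\,b_s^w(m/\mu,\,y,\,D_y/\mu),\qquad0\le s\le1.
\]
The function $b_s$ is real and smooth, is constant outside a compact subset of $\R^3$, and does not depend on $m$ or $\mu$.
\end{lemma}

\begin{proof}
The change of chart preserves $\tau$ and $|\zeta|^2$. It therefore induces a local symplectic map in $(\zeta,w)$ that commutes with rotations of $\zeta$. Translations in $w$ and rescaling join this map to its linear part, which lies in the connected group $SO(2)\times SL_2(\R)$. Hence it is locally the time-one map of an invariant Hamiltonian $b_s(|\zeta|^2,w)$, which we cut off. The flow of $\tau b_s$ lifts this map. Two homogeneous lifts differ by a translation in $\sigma$, which we absorb by adding a constant to $b_s$.

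By the semiclassical functional calculus with parameter $1/\mu$, the generator of $\mathsf W$ is a classical pseudodifferential operator on $\tau>0$ with principal symbol $\tau b_s$. So $A=\mathsf W^*U'U^*$ is pseudodifferential. It is microlocally unitary and commutes with $D_\sigma$.
\end{proof}

After shrinking the charts slightly, finitely many of these formulas cover all overlaps along $\Sigma$.

\subsection{Frequency blocks}

Choose a real $a\in C_c^\infty((1/2,2))$ with $\sum_ha(hs)^2=1$ for $s\ge1$, where $h$ runs over $1,\frac12,\frac14,\dots$. Put
\[
 K=h\lambda,\qquad E=h^2\lambda,\qquad\Delta_h=\int_\lambda^{\lambda+1}\Tr\bigl(a(h\sR)^2v_{\lambda'}(\cL')\bigr)\,d\lambda'.
\]
Thus $K$ is the size of the Landau index, and $E$ is the energy of $h^2\cL'$.

The blocks with $h>\lambda^{-1/3}$ contribute $O(\lambda)$, because $\Tr a(h\sR)^2\ll h^{-3}$. The sum of $a(h\sR)^2$ over $h<\lambda^{-3}$ is at most $C\lambda^{-3}\sR$, and $\sR\le C(\cL'+C)$ by subellipticity. These blocks therefore contribute $O(1)$. Of the remaining blocks, those with $E$ above a large constant $E_1$ are negligible by ellipticity. By \eqref{red},
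\begin{equation}\label{blocks}
 \int_\lambda^{\lambda+1}N'(\lambda')\,d\lambda'=A_M\lambda^2+\sum_{h\ge\lambda^{-3},\ E\le E_1}\Delta_h+O(\lambda).
\end{equation}
Since $N'(\lambda-C)\le N_M(\lambda)\le N'(\lambda+C)$, it suffices to bound this sum of $O(\log\lambda)$ terms. We call a block \emph{inner} if $E<\lambda^{-\delta}$ and \emph{outer} otherwise. The small constant $\delta>0$ is fixed in Subsection~\ref{outer}.

\section{A short exponential sum}\label{sum}

In this section $x$ is large, $\ell=\log\log x$, and implied constants are absolute.

\begin{theorem}\label{arith}
Let $g\in C^2(\R)$ be supported in $[1/2,2]$. For $2\le N\le x^{1/3}$ and $\alpha\in\R$,
\[
 \sum_ng(n/N)\,e\Bigl(\frac xn+\alpha n\Bigr)\ll\|g\|_{C^2}\frac{N\ell^5}{\log N}.
\]
\end{theorem}

Let $P_0$ be the least power of two above $\exp(4\ell^2)$. We write $\E_{q\sim P}$ for the average over the primes in $(P,2P]$.

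\begin{lemma}\label{multi}
Let $P_0\le P_1\le P_2\le P$, and let $1\le k\le\log x$ be an integer with $(2P_2)^{2k}\le x$. Let $\mathcal N\subset[1,2x^{1/3}]$ be a set of integers, and let $|c(q_1,q_2,q)|\le1$. Then
\begin{multline*}
 \E_{q\sim P}\sum_{n\in\mathcal N}\Bigl|\E_{q_1\sim P_1}\E_{q_2\sim P_2}\,c(q_1,q_2,q)\,e\Bigl(\frac x{nq_1q_2q}+\alpha nq_1q_2q\Bigr)\Bigr|\\
 \ll\frac{|\mathcal N|\ell}k+(2P_2)^{2k}P^5.
\end{multline*}
\end{lemma}

\begin{proof}
Put $l=\lceil\ell\rceil$. We may assume $k\ge l$. Sample $k$ primes independently and uniformly from each of $(P_1,2P_1]$ and $(P_2,2P_2]$. The inner average is the expectation of the average over the $k^2$ sampled pairs. The $2k$ primes are distinct except with probability $O(1/k)$, so it suffices to treat one sample of distinct primes. Let $Q$ be their product, and let $s$ run over the $k^2$ products $q_1q_2$.

The integers $\lfloor x/n\rfloor$, $n\in\mathcal N$, are distinct. Partition $\mathcal N$ according to $\lfloor x/n\rfloor\bmod Q$, and according to the position of $\alpha n\bmod1$ to within $P^{-4}$. The classes with fewer than $P$ elements contain $O(QP^5)$ elements in all.

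Fix one of the other classes $\mathcal C$. On it $\lfloor x/n\rfloor=r_0+Qr_n$, with distinct integers $r_n\in[0,x]$. Modulo one, the phase equals $r_n(Q/s)/q$, plus a term independent of $n$, plus $O(1/P)$. So it suffices to prove $\E_q\E_{n\in\mathcal C}|F_q(r_n)|\ll\ell/k$ for functions on $\mathbb Z/q\mathbb Z$ of the form
\[
 F_q(r)=k^{-2}\sum_sc'(s,q)\,e\Bigl(\frac{r\,(Q/s)}q\Bigr),\qquad|c'|\le1.
\]

Let $d_q$ be the density of $r_n\bmod q$ with respect to the uniform probability measure. A nonzero difference $r_n-r_{n'}$ has at most $\log x/\log P$ prime factors above $P$. By Chebyshev's bound,
\[
 \E_q\E_{r\bmod q}\,d_q(r)^2=\E_{n,n'}\E_q\,q\,\one_{q\mid r_n-r_{n'}}\ll P/|\mathcal C|+\log x\ll\log x.
\]
The inequalities of H\"older and Cauchy--Schwarz now give
\begin{equation}\label{holder}
 \E_q\E_n|F_q(r_n)|\le\bigl(\E_q\E_r\,d_q|F_q|^l\bigr)^{1/l}\ll\bigl(\E_q\E_r|F_q|^{2l}\bigr)^{1/2l},
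\end{equation}
because $(\log x)^{1/2l}\ll1$.

The last moment is at most the probability that $q$ divides
\[
 Z=Q/s_1+\dots+Q/s_l-Q/s_{l+1}-\dots-Q/s_{2l},
\]
where $q,s_1,\dots,s_{2l}$ are independent and uniform. Given $Z\ne0$, this probability is $O(\log x/P)$. If $Z=0$, no prime divides exactly one of the $s_i$. Then at most $l$ primes occur from each of the two lists, an event of probability at most
\[
 \Bigl(\binom kl(l/k)^{2l}\Bigr)^2\le(3l/k)^{2l}.
\]
Hence \eqref{holder} is $\ll l/k+P^{-1/2l}$. Finally, $P^{-1/2l}\le1/\log x\le1/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
We may assume $\log N\ge\ell^5$ and $\|g\|_{C^2}=1$. Let $P_*$ be the largest power of two not exceeding $N^{1/30}$. For $P_0\le P\le X$, the upper bound sieve \cite[Theorem~2.2]{HR74} shows that $O(X\log P_0/\log P)$ integers up to $X$ have no prime factor in $(P_0,P]$. Hence $O(N\ell^4/\log N)$ integers up to $2N$ either have at most two prime factors in $(P_0,P_*]$ or are divisible by the square of a prime above $P_0$.

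Up to this error, we may sum over the integers $nq_1q_2q$, where $P_0<q_1<q_2<q\le P_*$ are prime and $n$ has no prime factor in $(P_0,q]$. This representation is unique. Place $q_1,q_2,q$ in dyadic ranges with $P_1\le P_2\le P$. Let $\mathcal N$ be the set of $n\le2N/(P_1P_2P)$ with no prime factor in $(P_0,P]$.

Separate the variables in $g$ by Mellin inversion, which costs $O(1)$. The ordering of the primes can be put into $c(q_1,q_2,q)$. The condition linking $n$ and $q$ disappears on taking absolute values. Apply Lemma~\ref{multi} with $k=\lfloor\log N/(10\log2P_2)\rfloor$, so that $(2P_2)^{2k}P^5\le N^{1/2}$. The dyadic box contributes
\[
 \ll\frac{N\log P_0}{\log P_1\log P_2(\log P)^2}\cdot\frac{\ell\log P_2}{\log N}+N^{3/5}.
\]
There are $O(\log P)$ values of $P_2$, and the dyadic sums of $1/\log P_1$ and $1/\log P$ are $O(\ell)$. Since $\log P_0\ll\ell^2$, the total is $O(N\ell^5/\log N)$.
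\end{proof}

\section{Proof of Theorem~\ref{main}}\label{pmain}

From now on $\ell=\log\log\lambda$. The first three subsections prove the following estimate.

\begin{theorem}\label{inner}
For an inner block, $\Delta_h\ll\lambda\ell^6/\log(2+K)$.
\end{theorem}

\subsection{Landau levels}

For odd $m$ let $\Pi_m=\one_{[m-1,m+1)}(\Omega)$, and let $\Pi_m^0$ be the corresponding projection for $\Omega_0$. Define positive measures $\nu_m$ by
\[
 \int g\,d\nu_m=\Tr\bigl(g(\sR)a(h\sR)^2\Pi_m\bigr).
\]
Fix $\epsilon>0$, much smaller than $t_0$ and than the neighborhoods in Lemma~\ref{trans}. Choose finitely many $A_j\in\Psi^0$ whose sum is $1$ microlocally near $\Sigma$. We take their microsupports in $S^*M$ to meet $\Sigma$ and to have diameter at most $\epsilon$.

\begin{lemma}\label{levels}
For an inner block,
\[
 \Delta_h=\int_\lambda^{\lambda+1}\sum_{\substack{K/3\le m\le3K\\ m\ \mathrm{odd}}}\int v_{\lambda'}(m\mu)\,d\nu_m(\mu)\,d\lambda'+O(\lambda^{-\infty}).
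\]
For these $m$ and $|t|\le t_0$, we have $\hat\nu_m(t)\ll_Nh^{-2}(1+|t|/h)^{-N}$. Moreover, $\nu_m(J)\ll|J|/h$ for intervals $J$ of length at least one.
\end{lemma}

\begin{proof}
Put $m_*=\lambda^{-\delta/2}/h$. Let $B$ be a bounded semiclassical cutoff in $\{\rho\asymp1\}$ whose symbol varies on a scale at least $\lambda^{-\delta}$. If $B$ is microsupported in $\{I\le\lambda^{-3\delta/4}\}$, then $\|(h\Omega)^NB\|\ll\lambda^{-3N\delta/4}$, so $\one_{|\Omega|\ge m_*/2}B$ is negligible. If $B$ is microsupported in $\{I\ge\lambda^{-\delta/4}\}$, then $B=B_N(h\Omega)^N$ up to a negligible error, with $\|B_N\|\ll\lambda^{N\delta/4}$. In that case $B\one_{|\Omega|\le2m_*}$ is negligible.

By the second fact, $\Pi_m$ with $|m|\le m_*$ is microlocalized to $I\ll\lambda^{-\delta/4}$ at frequency $1/h$. There $e^{i\pi\Omega}=-1$, so
\begin{equation}\label{proj}
 \Pi_m=\frac1\pi\int_0^\pi e^{i\theta(\Omega-m)}\,d\theta
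\end{equation}
microlocally, and $F$ is negligible by flatness. Hence $(\cL'\Pi_m-m\Pi_m\sR)a(h\sR)$ is negligible. The function $g=\int_\lambda^{\lambda+1}v_{\lambda'}d\lambda'$ is uniformly Lipschitz. Testing on eigenfunctions of $\sR$ shows that $(g(\cL')\Pi_m-\Pi_mg(m\sR))a(h\sR)$ is also negligible.

By ellipticity and $p\asymp I\rho$, the range of $a(h\sR)^2g(\cL')$ is microlocalized to $I\ll\lambda^{-\delta}$. The first fact lets us insert $\sum_{|m|\le m_*}\Pi_m$ into its trace. This proves the formula for $\Delta_h$, since the supports of $a$ and $g$ force $K/3\le m\le3K$.

For $|t|\le t_0$, insert $A_j$ into the trace defining $\hat\nu_m(t)$ and pass to a normal chart, using \eqref{proj}. Let $\alpha(\sigma,\zeta,w;\tau)$ be the Weyl symbol of $UA_jU^*$. Up to a negligible error we obtain $\int e^{it\mu}a(h\mu)^2\beta_m(\mu)\,d\mu$, where
\[
 \beta_m(\mu)=\frac\mu{4\pi^2}\iint\bigl\langle\alpha^w(\sigma,\mu^{-1/2}u,\mu^{-1/2}D_u,w;\mu)e_m^1,e_m^1\bigr\rangle\,d\sigma\,dw.
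\]
The Calder\'on--Vaillancourt theorem gives $\beta_m^{(k)}(\mu)\ll_k\mu^{1-k}$, uniformly in $m$. Integration by parts gives the bound for $\hat\nu_m$. The bound for $\nu_m(J)$ follows by majorizing the indicator of a unit interval by a Schwartz function with spectrum in $[-t_0,t_0]$.
\end{proof}

Our estimates are uniform in $\lambda'$, so we write $\lambda$ for it. Put $T=c_0\log\lambda$. We take $c_0>0$ so small that each of the finitely many factors $e^{CT}$ in the next two subsections is at most $\lambda^{\delta/100}$. Apply Lemma~\ref{taub} to $\nu_m$ with $\xi_0=\lambda/m$, $W=\lambda^{1-\kappa}/m$ and $\mathcal D\asymp1/h$. Summing over $m$ gives
\begin{equation}\label{osc}
 \pm\sum_m\int v_\lambda(m\mu)\,d\nu_m(\mu)\le\frac{C\lambda}T+\sum_m\int k^\pm(t)e^{-it\lambda/m}\hat\nu_m(t)\,dt.
\end{equation}

\subsection{Propagation for logarithmic times}

Let $m\asymp K$ be odd and positive, let $\mu\asymp1/h$, and put $\eta=m/\mu$. Then $1/\mu\le\eta\ll\lambda^{-\delta}$. For $w=(y_0,y_0^*)$ and $\im\Gamma>0$, put $\langle\Gamma\rangle=|\Gamma|+1/\im\Gamma$ and
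\[
 \phi^\mu_{w,\Gamma}(u,y)=e_m^\mu(u)\Bigl(\frac{\mu\im\Gamma}\pi\Bigr)^{1/4}\exp\Bigl(i\mu\bigl(y_0^*(y-y_0)+\tfrac12\Gamma(y-y_0)^2\bigr)\Bigr).
\]
For bounded $w$, direct differentiation gives the $L^2$ bounds
\begin{equation}\label{der}
 \|\partial_\mu\phi\|\ll\sqrt\eta\,\langle\Gamma\rangle^C,\qquad\|\partial_w\phi\|\ll\mu\langle\Gamma\rangle^C,\qquad\|\partial_\Gamma\phi\|\ll\langle\Gamma\rangle^C.
\end{equation}
The Hermite factor contributes $O(m/\mu)$ to the first of these, and the Gaussian contributes $O(\mu^{-1/2}\langle\Gamma\rangle^C)$.

A \emph{beam} is a function
\[
 \mathcal B_U(\varphi,w,\Gamma)=U^*\bigl(\varphi(\sigma)e^{i\mu\sigma}\phi^\mu_{w,\Gamma}\bigr),
\]
where $\varphi$ is supported in an interval $J$ of length $O(\epsilon)$. Its \emph{axis} is the Reeb segment $J\times\{\zeta=0\}\times\{w\}$, which must lie well inside the chart.

Applied to a beam, each of $u$, $D_u/\mu$, $y-y_0$, $D_y/\mu-y_0^*$ and $D_\sigma/\mu-1$ gives a function of norm
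\begin{equation}\label{err}
 O\bigl(\sqrt\eta\,\langle\Gamma\rangle^C\|\varphi\|_{H^1}\bigr).
\end{equation}
By Taylor's formula, an operator in $\Psi^0$ therefore multiplies $\varphi$ by the restriction of its principal symbol to the axis, up to the error \eqref{err}. In particular, microlocal identities valid near the axis can be applied to beams with this error.

\begin{lemma}\label{beam}
For $|t|\le2T$,
\[
 e^{it\sR}\mathcal B_U(\varphi,w,i)=e^{i\mu s+i\gamma}\mathcal B_{U'}(\varphi(\cdot+s),w',\Gamma)+O_{L^2}\bigl(\sqrt\eta\,e^{CT}\|\varphi\|_{H^1}\bigr).
\]
For given $t$ and initial axis, the quantities $s,\gamma\in\R$, $w'$ and $\Gamma$ depend on $(m,\mu)$ only through $\eta$. They extend smoothly to $\eta\in[-1,1]$, where their $C^3$ norms and $\langle\Gamma\rangle$ are $O(e^{CT})$. At $\eta=0$ the new axis is the image of the old one under $\Phi_{-t,0}$. The chart $U'$ may be any chart that contains this image well inside.
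\end{lemma}

\begin{proof}
Within one chart, $e^{it\sR}$ replaces $\varphi$ by $e^{it\mu}\varphi(\cdot+t)$.

Consider a change of chart as in Lemma~\ref{trans}. The operator $A$ contributes a constant of modulus one. For $\mathsf W$ we use the propagation theorem for Gaussian states \cite{CR97}: the propagator on the fibre $\mu$ sends $\phi^\mu_{w,\Gamma}$ to
\begin{equation}\label{cr}
 e^{i\mu s+i\gamma}\phi^\mu_{w',\Gamma'}+O(\mu^{-1/2}\langle\Gamma\rangle^C).
\end{equation}
Here $w\mapsto w'$ is the time-one map of the Hamiltonian $b(\eta,\cdot)$, and $s$ is the classical action. The number $\Gamma'$ is the M\"obius image of $\Gamma$ under the differential of this map, and $\gamma$ is the metaplectic phase. None of these depends on $\mu$ for fixed $\eta$.

Expand $\varphi$ in Fourier modes $e^{i\xi\sigma}$. The modes with $|\xi|>\mu/2$ are absorbed in \eqref{err}. For the others, replace $\phi^\mu$ by $\phi^{\mu+\xi}$, apply \eqref{cr} on the fibre $\mu+\xi$, and return to the parameters $\mu$ and $\eta$. Since $m/(\mu+\xi)-\eta\ll|\xi|\eta/\mu$, the bounds \eqref{der} show that the total error is $O((1+|\xi|)\sqrt\eta\,\langle\Gamma\rangle^C)$. What remains is the factor $e^{i(\mu+\xi)s+i\gamma}$, and $e^{i\xi s}$ translates $\varphi$ by $s$. Thus a change of chart also has the asserted form, with error \eqref{err}.

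Cover the Reeb trajectory of the initial axis by a sequence of $O(T)$ such steps, chosen independently of $m$ and $\mu$. The parameters are transformed by smooth maps from a bounded family, defined for all real $\eta$. The chain rule gives the bounds $O(e^{CT})$. The axes for the actual value of $\eta$ stay within $O(\eta e^{CT})=o(1)$ of those for $\eta=0$, so the same sequence of charts applies. The errors add, because $e^{it\sR}$ is unitary.
\end{proof}

\begin{proposition}\label{trace}
Let $t_0/4\le|t_1|\le2T$, and let $k$ range over a bounded subset of $C_c^\infty([-\epsilon,\epsilon])$. There are a complex measure $\varrho$ of total variation $O(1)$ and functions $S_\omega$ on $[-1,1]$, all independent of $m$ and $\mu$, such that
\[
 \int k(t-t_1)e^{-it\mu}\hat\nu_m(t)\,dt=\mu\,a(h\mu)^2\int e^{i\mu S_\omega(m/\mu)}\,d\varrho(\omega)+O(\mu\lambda^{-\delta/4}).
\]
Moreover,
\begin{equation}\label{phase}
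 \im S_\omega\ge0,\qquad\|S_\omega\|_{C^3}\ll e^{CT},\qquad|\re S_\omega(0)+t_1|\le t_0/8.
\end{equation}
\end{proposition}

\begin{proof}
Put $g(\xi)=\int k(t)e^{it\xi}dt$. Up to a negligible error, the left side is
\[
 \sum_j\Tr\bigl(e^{it_1(\sR-\mu)}Z_j\bigr),\qquad Z_j=g(\sR-\mu)a(h\sR)^2\Pi_mA_j.
\]
In a normal chart, $Z_j$ becomes $\chi(\sigma)g(D_\sigma-\mu)a(hD_\sigma)^2\Pi_m^0A$. Here $A=UA_jU^*$, and $\chi$ is a cutoff to an interval of length $O(\epsilon)$. Fourier inversion in $\sigma$ and the coherent state resolution of the identity in $y$ express this operator as
\[
 \frac1{4\pi^2}\iint\mu'a(h\mu')^2g(\mu'-\mu)\,\bigl|\chi e^{i\mu'\sigma}\phi^{\mu'}_{w,i}\bigr\rangle\bigl\langle A^*e^{i\mu'\sigma}\phi^{\mu'}_{w,i}\bigr|\,dw\,d\mu'.
\]
Values of $w$ at distance more than $\epsilon$ from the microsupport of $A$ contribute negligibly.

Let $\alpha_w(\sigma)$ be the principal symbol of $A^*$ at $(\sigma,0,w)$. Put $\mu'=\mu+\xi$, and use \eqref{der}, \eqref{err} and the rapid decay of $g$. Up to $O(\mu\sqrt\eta)$, the $j$th trace equals
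\[
 \frac{\mu\,a(h\mu)^2}{4\pi^2}\iint g(\xi)\bigl\langle e^{it_1(\sR-\mu)}\mathcal B_U(\chi e^{i\xi\sigma},w,i),\ \mathcal B_U(\alpha_we^{i\xi\sigma},w,i)\bigr\rangle\,dw\,d\xi.
\]

Apply Lemma~\ref{beam}. If the transported axis at $\eta=0$ is at distance at least $\epsilon$ from the original one, a microlocal cutoff shows that the inner product is within the error of that lemma. Otherwise take $U'=U$; then $s(0)=O(\epsilon)$. A Gaussian integral gives
\[
 \langle\phi^\mu_{w',\Gamma},\phi^\mu_{w,i}\rangle=c(\Gamma)e^{i\mu q},\qquad|c(\Gamma)|\le1.
\]
Here $q$ is a polynomial of degree two in $(w,w')$ with coefficients rational in $\Gamma$. It does not depend on $\mu$, it vanishes for $w'=w$, and $\im q\gg\langle\Gamma\rangle^{-C}|w'-w|^2$.

Put $\omega=(j,w)$ and $S_\omega=s-t_1+q$, regarded as a function of $\eta$. The main term of the inner product is $e^{i\mu S_\omega(\eta)}$ times the bounded amplitude
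\[
 e^{i\gamma+i\xi s}\,c(\Gamma)\,\langle\chi(\cdot+s),\alpha_w\rangle.
\]
Replacing the amplitude by its value at $\eta=0$ costs $O((1+|\xi|)\eta e^{CT})$. Integration in $\xi$ then defines a measure $\varrho$ with bounded density in $w$.

We discard those $w$ for which $|w'(0)-w|>\lambda^{-\delta/2}$. For them $\mu\im S_\omega(\eta)\gg\lambda^{1/2-\delta}e^{-CT}$, so their contribution is negligible. For the remaining $w$ we have $q(0)=o(1)$, and \eqref{phase} follows.
\end{proof}

\subsection{Cancellation between the levels}

\begin{lemma}\label{cancel}
Let $1\ll K\le\lambda^{(1-\delta)/2}$, and let $S$ satisfy \eqref{phase} with $t_0/4\le|t_1|\le2T$. Then
\[
 \sum_{m\ \mathrm{odd}}\frac Km\,a\Bigl(\frac Km\Bigr)^2\exp\Bigl(i\frac\lambda mS\Bigl(\frac{m^2}\lambda\Bigr)\Bigr)\ll\frac{K\ell^5}{\log(2+K)}.
\]
\end{lemma}

\begin{proof}
We may assume $K\ge2$. Write $S=S_1+iS_2$ and $x=\lambda|S_1(0)|/2\pi$, so that $\lambda\ll x\ll\lambda\log\lambda$. Since $S_2\ge0$ on $[-1,1]$, Glaeser's inequality $|S_2'|^2\ll\|S_2\|_{C^2}S_2$ holds on $[-1/2,1/2]$. Thus $\sqrt{S_2}$ has Lipschitz constant $O(e^{CT})$ there. We detect odd $m$ by $(1-e(m/2))/2$, which only adds a linear phase.

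Suppose first that $K\le\lambda^{1/4}$. With $\mu=\lambda/m$ and $\eta=m^2/\lambda$, we have $\mu\eta^2\ll\lambda^{-1/4}$. Hence
\[
 e^{i\mu S(\eta)}=e^{-\lambda S_2(0)/m}\exp\Bigl(i\frac{\lambda S_1(0)}m+iS_1'(0)m\Bigr)+O(e^{CT}\lambda^{-1/8}).
\]
The weights $r\mapsto r^{-1}a(1/r)^2e^{-b/r}$ are bounded in $C^2$, uniformly for $b\ge0$. Theorem~\ref{arith} gives the claim, after complex conjugation if $S_1(0)<0$.

Now let $K>\lambda^{1/4}$. Cut the sum into intervals of length $H=\sqrt K$. On each of them $\eta$ varies by $O(KH/\lambda)$, and $\sqrt\mu\,KH/\lambda\ll\lambda^{-\delta/2}$. So the modulus of the summand is constant there up to $O(\lambda^{-\delta/4})$. Write $S_1(\eta)=S_1(0)+\eta\tilde S(\eta)$. The real phase is
\[
 \lambda S_1(0)/m+m\tilde S(m^2/\lambda).
\]
The last term has second derivative $O(e^{CT}K/\lambda)$, so it is affine on each interval up to $O(\lambda^{-\delta/2})$.

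It remains to save a power of $\lambda$ in $\sum e(x/m+\alpha m)$ over one interval. Put $\Lambda_j=x/K^{j+1}$. For $j\ge2$, van der Corput's estimate \cite[Theorems~5.9, 5.11, 5.13]{Tit86} bounds this sum by a constant times
\[
 H\Lambda_j^{1/(2^j-2)}+H^{1-2^{2-j}}\Lambda_j^{-1/(2^j-2)}.
\]
Take the least $j\ge2$ with $\Lambda_j\le K^{-1/4}$. Then $j\le4$. If $j=2$, then $H^2\Lambda_2=x/K^2\gg\lambda^\delta$, and the bound is $O(H\lambda^{-\delta/2})$. If $j=3$ or $4$, then $\Lambda_j\ge K^{-5/4}$, and the bound is $O(HK^{-1/56})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inner}]
Cut $k^\pm$ in \eqref{osc} smoothly into pieces supported within $\epsilon$ of the points $t_1=n\epsilon$, where $t_0/4\le|t_1|\le2T$. The $n$th piece is $O(1/|n|)$ with all its derivatives. Apply Proposition~\ref{trace} with $\mu=\lambda/m$. As $\varrho$ and $S_\omega$ do not depend on $m$, we may sum over $m$ under the integral and apply Lemma~\ref{cancel}. The last sum in \eqref{osc} is therefore
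\[
 \ll\sum_{1\le|n|\ll T}\frac1{|n|}\Bigl(\frac{\lambda\ell^5}{\log(2+K)}+\lambda^{1-\delta/4}\Bigr)\ll\frac{\lambda\ell^6}{\log(2+K)}.
\]
The term $\lambda/T$ is smaller. Lemma~\ref{levels} completes the proof.
\end{proof}

\subsection{The outer blocks}\label{outer}

Here $h$ is the semiclassical parameter. Let $G_s=\exp(sH_p)$. The operator $e^{it\cL'/K}$ is the semiclassical propagator of $h^2\cL'$ at time $s=t/E$. We write $\mathcal S$ for a shell $\{\rho\asymp1,\ p\asymp E\}$, whose constants will be enlarged finitely many times. Its volume is $O(E)$, and $|dp|\asymp\sqrt E$ on it.

Suppose that $\lambda^{-\delta}\le E\le E_0$, where $E_0$ is a small constant. We now allow any $T$ with
\begin{equation}\label{T}
 t_0\le T\le\min\{\log^2(1/E),\ \delta\log\lambda\},
\end{equation}
and put $Y=e^T/E\le\lambda^{2\delta}$.

The flow of $I\rho$ is $G^0_s(z)=\Phi_{sI(z),s\rho(z)}(z)$, and
\begin{equation}\label{shear}
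 dG_s^0=d\Phi_{sI,s\rho}+s\,(H_\rho\otimes dI+H_I\otimes d\rho).
\end{equation}
Fix any $A>0$ and let $|s|E\le A\log(1/E)$. On $\mathcal S$, the derivatives of $G_s^0$ of order $k$ are $O_k(E^{-C_Ak})$. The flow $(G_s^0)^{-1}G_s$ is generated by $(p-I\rho)\circ G_s^0$, which is $O(E^\infty)$ with all its derivatives. Therefore
\begin{equation}\label{close}
 G_s=G_s^0+O(E^\infty)\quad\text{in every }C^k(\mathcal S),\qquad|s|E\le A\log(1/E).
\end{equation}
Composing such steps, we see that orbits stay in a shell for $|s|\ll T/E$, and that
\begin{equation}\label{flow}
 |\partial^\alpha G_s|\le C_\alpha Y^{C|\alpha|},\qquad|s|\ll T/E.
\end{equation}

Call $T$ \emph{admissible} if it satisfies \eqref{T} and the following condition. Whenever $z\in\mathcal S$, $1\ll sE\ll T$ and $\dist(G_sz,z)\le E$, the differential of $(s,z)\mapsto G_sz-z$ in a normal chart has a $2\times2$ minor of modulus at least $E$.

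\begin{proposition}\label{dg}
If $\delta$ is small enough, then $\Delta_h\ll\lambda/T$ for every admissible $T$. For $E_0\le E\le E_1$ we have $\Delta_h\ll\lambda$.
\end{proposition}

\begin{proof}
\emph{The recurrent set.} Let $r=Y^{-C_1}$. Let $\mathcal R$ be the set of $z\in\mathcal S$ such that $\dist(G_sz,z)\le r$ for some $s\in[t_0/E,T/E]$. Let $\mathcal R'$ be the cone generated by its $Y^{-C}r$-neighborhood. By \eqref{flow} and homogeneity, each point of $\mathcal R'\cap\mathcal S$ returns to within $O(r)$ of itself during a time interval of length $r$ in the range $1\ll sE\ll T$.

Divide the $(s,z)$-region into $Y^{O(1)}$ cubes of side $Y^{-C}$. By admissibility, \eqref{flow} and the inverse function theorem, the returning pairs have volume $O(Y^Cr^2)$. Thus $\mathcal R'\cap\mathcal S$ has volume $O(Y^Cr)$, where $C$ does not depend on $C_1$ or $\delta$. Fix $C_1\ge3$ so that this volume is $O(E/Y)$. Then fix $\delta$ so small that all the powers $Y^C$ below are at most $\lambda^{\kappa/10}$.

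Choose semiclassical operators $B_1$ and $B_2$, microsupported in $\mathcal S\setminus\mathcal R$ and $\mathcal S\cap\mathcal R'$, with symbols varying on the scale $Y^{-C}$, such that
\[
 B_1B_1^*+B_2B_2^*=a(h\sR)^2\quad\text{microlocally on }\{E/2\le p\le2E\}.
\]
Define positive measures by $\int g\,d\nu^i=\Tr(B_i^*g(\cL'/K)B_i)$. By ellipticity, $\Tr(a(h\sR)^2v_\lambda(\cL'))$ equals $\sum_i\int v_\lambda(K\xi)\,d\nu^i(\xi)$ up to a negligible error. We check the hypotheses of Lemma~\ref{taub} with $W=\lambda^{1-\kappa}/K$ and $\varepsilon=h\lambda^{\kappa/2}$.

\emph{Densities.} An interval of length $1/\varepsilon$ corresponds to an interval of length $E\lambda^{-\kappa/2}$ for $h^2\cL'$. By ellipticity we may insert a cutoff to the corresponding layer of $p$, and then take Hilbert--Schmidt norms. The layer has volume $O(E\lambda^{-\kappa/2})$ in $\mathcal S$. Since $\mathcal R'$ is conic, the part of the layer in $\mathcal R'$ has volume $O(E\lambda^{-\kappa/2}/Y)$. Multiplying by $h^{-3}\varepsilon$ gives $\mathcal D\ll\lambda$ for $\nu^1$ and $\mathcal D\ll\lambda/Y$ for $\nu^2$.

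\emph{Short times.} For $|s|\le cE$, the usual parametrix writes $\hat\nu^i(sE)$ as an oscillatory integral over phase space with phase $(sp+O(s^2))/h$. Its amplitude varies on the scale $Y^{-C}$, and the gradient of the phase is $\gg|s|\sqrt E/h$. If $|s|\ge\varepsilon/E$, each integration by parts gains a factor $Y^C\lambda^{-\kappa/2}$. So the integral is negligible.

\emph{Longer times.} For $cE\le s\le t_0/E$, an orbit from the microsupport of $B_i$ stays in one chart, and $\sigma'$ increases at the rate $I+O(E^\infty)$. Hence $\dist(G_sz,z)\gg E^2$, which exceeds $r$. On the microsupport of $B_1$ the distance exceeds $r$ up to $s=T/E$.

Egorov's theorem holds to all orders for these times. Indeed, the $k$th term of its expansion is $h^k$ times an iterated time integral of products of derivatives of the symbols and of the flow, with $O(k)$ derivatives in all. By the group law, each factor is composed with a single map $G_{s'}$. By \eqref{flow}, this term has size $O_k((hY^C)^k)$, varies on the scale $Y^{-C}$, and is supported in the transported support.

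Cut $B_iB_i^*$ into $Y^{O(1)}$ pieces of diameter $Y^{-C}r$. The flow moves each piece off itself, so its trace against the propagator is negligible. Since $\hat\nu^i(-t)=\overline{\hat\nu^i(t)}$, we conclude that $\hat\nu^2$ is negligible for $\varepsilon\le|t|\le t_0$, and that $\hat\nu^1$ is negligible for $\varepsilon\le|t|\le T$.

Apply Lemma~\ref{taub} to $\nu^1$ with time $T$, and to $\nu^2$ with time $t_0/2$. This gives $\Delta_h\ll\lambda/T+\lambda/Y\ll\lambda/T$. For $E_0\le E\le E_1$, use a single operator $B$ and decrease $t_0$ so that only short times occur. The same lemma gives $\Delta_h\ll\lambda$.
\end{proof}

\begin{lemma}\label{twist}
If $c_1>0$ and then $E_0$ are small enough, $T=c_1\log(1/E)$ is admissible.
\end{lemma}

\begin{proof}
In the coordinates $(\sigma',\zeta,w,\tau)$ we have $H_\rho=\partial_{\sigma'}$. The field $H_I$ is orthogonal to it and has length $\asymp\sqrt E$. Let $\mathbf v=\partial/\partial|\zeta|$, so that $dI(\mathbf v)\asymp\sqrt E$ and $d\rho(\mathbf v)=0$. By \eqref{shear} and \eqref{close},
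\[
 \partial_sG_s=\rho H_I+O(E),\qquad dG_s\mathbf v-\mathbf v=s\,dI(\mathbf v)H_\rho+O(e^{CT}).
\]
Here $s\,dI(\mathbf v)\gg E^{-1/2}$, while $e^{CT}\le E^{-1/4}$ for small $c_1$. The two vectors therefore span a parallelogram of area $\gg1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{levels}, the blocks with $K<1/3$ are negligible. By Theorem~\ref{inner}, the other inner blocks contribute
\[
 \ll\lambda\ell^6\sum_{1\le j\ll\log\lambda}\frac1j\ll\lambda\ell^7.
\]
By Proposition~\ref{dg} and Lemma~\ref{twist}, the outer blocks contribute $\ll\lambda+\sum\lambda/\log(1/E)\ll\lambda\ell$, since $E$ runs through a geometric progression in $[\lambda^{-\delta},E_0]$. The theorem follows from \eqref{blocks}.
\end{proof}

\section{Proof of Theorem~\ref{anosov}}\label{panosov}

Assume that the Reeb flow is Anosov. We first lengthen the admissible time for the outer blocks.

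\begin{lemma}\label{hyp}
If $E_0$ is small enough, $T=\min\{\log^2(1/E),\delta\log\lambda\}$ is admissible.
\end{lemma}

\begin{proof}
Along $\Sigma$, the differential $d\Phi_{t,0}$ is bounded in the radial direction. It is also bounded on the symplectic normal bundle, because it preserves the Hessian of $I$. So the unstable line dominates all other directions. By the cone criterion, this persists on the invariant set $\{I\le\eta_1\rho,\ \rho\asymp1\}$ for small $\eta_1$. There we have a continuous splitting $\mathcal E^u\oplus\mathcal E^{cs}$, which is invariant under all $\Phi_{t,\theta}$ by uniqueness. For some $\beta>0$ and all $t\ge0$, the map $d\Phi_{t,\theta}$ expands $\mathcal E^u$ by $\gg e^{\beta t}$ and has norm $O(e^{\beta t/2})$ on $\mathcal E^{cs}$.

The bounded invariant fields $H_I,H_\rho$ lie in $\mathcal E^{cs}$, and the bounded invariant forms $dI,d\rho$ vanish on $\mathcal E^u$. By \eqref{shear}, $dG_s^0$ preserves the splitting, expands $\mathcal E^u$ by $\gg e^{\beta sI}$, and has norm $O(e^{\beta sI/2}+s)$ on $\mathcal E^{cs}$.

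Fix a thin cone field about $\mathcal E^u$ and a large constant $A$. By \eqref{close}, if $A\le sE/\log(1/E)\le2A$, then $dG_s$ preserves this cone field and expands its vectors by at least $1/E$. Every longer time is a sum of such steps. For shorter times we use \eqref{close} directly. Hence, if $sE\ge c_1\log(1/E)$ and $\mathbf v\in\mathcal E^u$ is a unit vector, then $dG_s\mathbf v$ lies in the cone and has length at least $E^{-c}$ for some $c>0$.

On the other hand, $\partial_sG_s=H_p$ has length $\asymp\sqrt E$ and lies within $O(E^\infty)$ of $\mathcal E^{cs}$. So $\partial_sG_s$ and $dG_s\mathbf v-\mathbf v$ span an area $\gg\sqrt E$. Lemma~\ref{twist} covers the times with $sE\le c_1\log(1/E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{anosov}]
By Proposition~\ref{dg} and Lemma~\ref{hyp}, the outer blocks contribute
\[
 \ll\lambda+\lambda\sum_{1\le j\ll\log\lambda}\Bigl(\frac1{j^2}+\frac1{\log\lambda}\Bigr)\ll\lambda.
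\]

For the inner blocks take $T=c_0\log\lambda$ again. We use \cite[Lemma~2.1]{DZ16}: for an Anosov flow $\varphi_t$ on a closed three-manifold and fixed $t_*>0$, the pairs $(z,t)$ with $t_*\le t\le T$ and $\dist(\varphi_tz,z)\le r$ have measure $O(r^3e^{CT})$.

Take $r\asymp\lambda^{-\delta/2}$. In the proof of Proposition~\ref{trace}, the measure $\varrho$ has bounded density in $w$ and is carried by those $w$ with $|w'(0)-w|\le\lambda^{-\delta/2}$ and $s(0)=O(\epsilon)$. For such $w$, every point of the axis returns to within $r$ of itself during a time interval of length $\gg r$ near $-t_1$. The recurrence bound, applied to the Reeb flow or its reverse, shows that these $w$ have area $O(r^2e^{CT})$. After decreasing $c_0$, the total variation of $\varrho$ is $O(\lambda^{-\delta/2})$.

The last sum in \eqref{osc} is then $O(\lambda^{1-\delta/4}\ell)$, so each inner block is $O(\lambda/\log\lambda)$. There are $O(\log\lambda)$ of them, and \eqref{blocks} gives $R_M(\lambda)=O(\lambda)$.
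\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ber77} P. B\'erard, On the wave equation on a compact Riemannian manifold without conjugate points, \emph{Math. Z.} 155 (1977), 249--276.
\bibitem{CdV23} Y. Colin de Verdi\`ere, A proof of a trace formula by Richard Melrose, \emph{Adv. Nonlinear Stud.} 23 (2023), 20220054.
\bibitem{VHT18} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat, Spectral asymptotics for sub-Riemannian Laplacians, I, \emph{Duke Math. J.} 167 (2018), 109--174.
\bibitem{CRR99} M. Combescure, J. Ralston and D. Robert, A proof of the Gutzwiller semiclassical trace formula using coherent states decomposition, \emph{Comm. Math. Phys.} 202 (1999), 463--480.
\bibitem{CR97} M. Combescure and D. Robert, Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow, \emph{Asymptot. Anal.} 14 (1997), 377--404.
\bibitem{DS99} M. Dimassi and J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.
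\bibitem{DG75} J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29 (1975), 39--79.
\bibitem{DZ16} S. Dyatlov and M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016), 543--577.
\bibitem{Gal71} P. X. Gallagher, A larger sieve, \emph{Acta Arith.} 18 (1971), 77--81.
\bibitem{Gei08} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.
\bibitem{HR74} H. Halberstam and H.-E. Richert, \emph{Sieve Methods}, Academic Press, 1974.
\bibitem{Ivr98} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.
\bibitem{Kar95} A. A. Karatsuba, Fractional parts of functions of a special form, \emph{Izv. Math.} 59 (1995), 721--740.
\bibitem{MZ26} S.-C. Mao and Y. Zhang, Spectral asymptotics of sub-Riemannian Laplacians on compact Heisenberg manifolds, arXiv preprint, September 2026.
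\bibitem{Mel84} R. B. Melrose, The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two, \emph{J. Analyse Math.} 44 (1984/85), 134--182.
\bibitem{Mel86} R. B. Melrose, Propagation for the wave group of a positive subelliptic second-order differential operator, in \emph{Hyperbolic Equations and Related Topics}, Academic Press, 1986, 181--192.
\bibitem{MS78} A. Menikoff and J. Sj\"ostrand, On the eigenvalues of a class of hypoelliptic operators, \emph{Math. Ann.} 235 (1978), 55--85.
\bibitem{Met76} G. M\'etivier, Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques, \emph{Comm. Partial Differential Equations} 1 (1976), 467--519.
\bibitem{RV15} N. Raymond and S. V\~u Ng\d{o}c, Geometry and spectrum in 2D magnetic wells, \emph{Ann. Inst. Fourier} 65 (2015), 137--169.
\bibitem{RS76} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups, \emph{Acta Math.} 137 (1976), 247--320.
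\bibitem{Rud60} W. Rudin, Trigonometric series with gaps, \emph{J. Math. Mech.} 9 (1960), 203--227.
\bibitem{Sav19} N. Savale, Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case, arXiv:1909.00409.
\bibitem{Str16} R. S. Strichartz, Spectral asymptotics on compact Heisenberg manifolds, \emph{J. Geom. Anal.} 26 (2016), 2450--2458.
\bibitem{Tit86} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.
\bibitem{Wal63} A. Walfisz, \emph{Weylsche Exponentialsummen in der neueren Zahlentheorie}, VEB Deutscher Verlag der Wissenschaften, 1963.
\bibitem{Wei75} A. Weinstein, Fourier integral operators, quantization, and the spectra of Riemannian manifolds, in \emph{G\'eom\'etrie symplectique et physique math\'ematique}, CNRS, 1975, 289--298.
\bibitem{Zwo12} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
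\end{thebibliography}

\end{document}
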